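\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\comp}{\mathbb{C}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{rem}{Remark}
\title{Finsler spheres with fewer closed geodesics\\ than Katok's examples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On every sphere of odd dimension $n\ge 5$ we construct a Finsler metric of
class $C^{1,1}$, smooth except along one closed geodesic, which has exactly
$n$ closed geodesics. Hence the lower bound $n+1$ conjectured by Anosov fails
in this class. For $n\ge 6$ we also obtain bumpy metrics of class
$C^{[(n+1)/2]}$ with Katok's number of closed geodesics and positive
topological entropy.
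\end{abstract}

\section{Introduction}
\label{sec:intro}

How few closed geodesics can a Finsler metric on the sphere $S^n$ have? A
Riemannian metric has infinitely many. For $n=2$ this is due to Bangert
\cite{Ba} and Franks \cite{Fr}; for higher dimensions see the recent preprints
\cite{OA} and \cite{CDZ}. In contrast, Katok \cite{Ka1} found non-reversible
metrics with only $2[(n+1)/2]$ closed geodesics, see also \cite{Zi}. Anosov
\cite{An} conjectured in 1974 that this is the least possible number, whereas
Ziller \cite{Zi} proposed the bound $n$, cf.\ \cite{Lo} and
\cite[Sec.~1.1]{SZ}. For metrics near the round one, these are the bounds
supplied by Morse theory and by Lusternik--Schnirelmann theory, respectively,
on the space of oriented great circles. They differ exactly when $n$ is odd.

Bangert and Long \cite{BL} proved the conjecture for $n=2$. Rademacher
\cite{Ra} and Duan and Long \cite{DL} found a second closed geodesic for
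bumpy metrics in all dimensions, and \cite{Ra} closes with the question of the
optimal bound. For bumpy metrics Anosov's bound was established by Wang
\cite{Wa} under a pinching condition, and by Duan, Long and Wang \cite{DLW}
under conditions on the Morse indices. For degenerate pinched metrics we refer
to \cite{DD} and to the overview in \cite{SZ}, and for the analogous problem on
convex hypersurfaces to \cite{CGG}. To our knowledge no metric with fewer
closed geodesics than Katok's has been found, in any class of metrics for which
the geodesic flow is defined.

We construct such metrics. They are uniformly convex and their first
derivatives are Lipschitz continuous, so a geodesic is determined by its initial
velocity. The definitions are recalled in Section~\ref{sec:crit}.

\begin{thm}
\label{thm:main}
Let $n\ge5$ be odd. There is a non-reversible Finsler metric of class $C^{1,1}$
on $S^n$ with exactly $n$ geometrically distinct closed geodesics. It is of
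class $C^\infty$ at all non-zero vectors except the velocity vectors of one of
these geodesics, and it can be chosen arbitrarily $C^{1,1}$-close to the round
metric.
\end{thm}

So in this class Anosov's conjecture is false and Ziller's bound is attained.
The metrics are not of class $C^2$ along the exceptional geodesic, and
\emph{the conjecture for smooth metrics remains open}. A recent counterexample
of limited regularity to a different conjecture, on the existence of an
elliptic closed characteristic, is given in \cite{Sh}.

On a surface, positive topological entropy forces infinitely many closed
geodesics \cite{Ka2}. Our method shows that in higher dimensions it does not
force even one closed geodesic beyond Katok's number. Here the regularity grows
with the dimension.

\begin{thm}
\label{thm:entropy}
Let $n\ge6$ and $s=[(n+1)/2]$. Arbitrarily $C^s$-close to the round metric on
$S^n$ there is a bumpy Finsler metric of class $C^s$ which has exactly $2s$
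geometrically distinct closed geodesics and whose geodesic flow has positive
topological entropy.
\end{thm}

The closest earlier result known to us is by \c{C}ineli \cite{Ci}. It concerns
Hamiltonian diffeomorphisms which are pseudo-rotations in a generalized sense.

The proof of Theorem~\ref{thm:main} starts from a Katok metric for which two
closed geodesics have the same length. They are two critical points of a
Hamiltonian on the space of oriented great circles. It is easy to merge these
points, but one has to do so without creating closed geodesics of any length.
In Proposition~\ref{pro:stop} we bring the Hamiltonian flow to rest along an
arc joining the two points. This is done by a generating function which is
singular on a family of invariant tori. Off these tori the new flow is
conjugate to the old one, and on them only its speed changes. In
Proposition~\ref{pro:collapse} we collapse the arc to a point by a symplectic
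map, and we show that the second derivatives of the Hamiltonian stay bounded.

Stopping an irrational flow on a torus goes back to Stepanoff, cf.\ \cite{Ox}.
Limits of conjugate flows are the basis of \cite{AK} and \cite{Ka1}. The idea
of merging fixed points by collapsing an invariant tree is due to Buhovsky,
Humili\`ere and Seyfaddini \cite{BHS}, who use it for Hamiltonian
homeomorphisms. What we need in addition is a Lipschitz vector field and
control of the orbits of all periods.

\section{Closed geodesics and critical points}
\label{sec:crit}

A \emph{Finsler metric of class $C^{1,1}$} (resp.\ $C^r$, $r\ge2$) on a compact
manifold $M$ is a function $F:TM\to[0,\infty)$ with the following properties.
It is positively homogeneous of degree one, it is of this class outside the
zero section, and $F^2-c|\cdot|^2$ is convex on the tangent spaces for some
$c>0$ and some Riemannian norm $|\cdot|$. Then the Legendre transformation is
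locally bi-Lipschitz, and the dual norm $F^*$ has the same properties. The
geodesics are the projections of the integral curves of the Hamiltonian vector
field of $F^*$, which is locally Lipschitz. As in \cite{Ra}, closed geodesics
are \emph{geometrically equivalent} if they have the same trace and the same
orientation. A metric of class $C^2$ is \emph{bumpy} if no eigenvalue of the
linearized Poincar\'e mapping of a closed geodesic is a root of unity.

We write the points of $T^*S^n$ as pairs $(x,p)$ of orthogonal vectors in
$\R^{n+1}$ with $|x|=1$. For a Hamiltonian $H$ we denote the flow by
$\phi_H^t$. The flow of $H_0=|p|$ has period $2\pi$. The quotient $Q$ of
$\{H_0=1\}$ by this flow is the Grassmannian of oriented planes in $\R^{n+1}$.
It is simply connected, has dimension $2n-2$, and carries the reduced
symplectic form $\Omega$. For $K\in C^{1,1}(Q)$ let
\[
\hat K(x,p)=|p|\;K\bigl(x\wedge p/|p|\bigr).
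\]
The flow of $\hat K$ commutes with that of $H_0$ and covers the flow of $K$.

\begin{dfn}
Let $z$ be a non-constant periodic orbit of $K$ with least period $T$. Its
\emph{phase} $\sigma\in\R/2\pi\Z$ is defined by
$\phi_{\hat K}^T=\phi_{H_0}^\sigma$ on the fibre over $z(0)$. We call
$(T,\sigma)$ the \emph{type} of $z$.
\end{dfn}

Integrate the Liouville form over a lift of $z$ to $\{H_0=1\}$, closed up
inside the fibre. For any disc $\Delta$ spanning $z$ this gives
\begin{equation}
\label{eq:phase}
\sigma\equiv T\,K(z)-\int_\Delta\Omega \pmod{2\pi}.
\end{equation}

For small $\eps>0$ the square of $H_0+\eps\hat K$ is uniformly convex on the
fibres. Hence $H_0+\eps \hat K$ is the dual norm of a Finsler metric
$F_{\eps K}$. This metric has the regularity of $K$, both globally and locally,
and it converges in the corresponding norm to the round metric as $\eps\to0$.
Up to rescaling the covectors, its geodesic flow is
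$\phi^t_{H_0}\circ\phi_{\hat K}^{\eps t}$. In particular it has the flow
$\phi_K^{\eps t}$ as a factor.

\begin{lem}
\label{lem:lift}
Suppose that the periodic orbits of $K\in C^{1,1}(Q)$ have only countably many
types. Then for all small $\eps>0$ outside a countable set, the closed geodesics
of $F_{\eps K}$ are exactly the oriented great circles which are critical
points of $K$, together with their iterates.
\end{lem}

\begin{proof}
Over a critical point the geodesic flow is $\phi_{H_0}^{(1+\eps K)t}$, which
gives a closed geodesic of length $2\pi/(1+\eps K)$. Any other closed geodesic
projects to a periodic orbit of some type $(T,\sigma)$. Then
$T/\eps+\sigma\in2\pi\q$, and this holds for only countably many $\eps$.
\end{proof}

For $s\ge2$ we put $a_j=2^{(j-1)/s}$ and $a=(a_1,\dots,a_s)$. If
$m\in\Z^s\setminus\{0\}$, then $\langle m,a\rangle$ is a non-zero algebraic
integer in a field of degree $s$, and its conjugates are $O(|m|)$. Since its
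norm is a non-zero integer, there is $c>0$ with
\begin{equation}
\label{eq:dio}
|\langle m,a\rangle|\ge c\,|m|^{1-s}\qquad\text{for all } m\in\Z^s\setminus\{0\}.
\end{equation}
Write $\R^{n+1}=\comp^s\oplus\R^{n+1-2s}$, where $0\le n+1-2s\le2$. Let $A$ act
on the first summand by ${\rm diag}(ia_1,\dots,ia_s)$ and on the second by
zero. The group $\exp(tA)$ is dense in a torus $T^s$, and its action on $Q$ is
the flow of the function $\mu$ with $\hat\mu(x,p)=\langle p,Ax\rangle$. The
metrics $F_{\eps\mu}$ are Katok's examples.

\begin{lem}
\label{lem:katok}
The critical points of $\mu$ are the $s$ coordinate lines of $\comp^s$ and, if
$n+1-2s=2$, the plane $\R^2$, each with both orientations. The periodic orbits
of $\mu$ have only finitely many types.
\end{lem}

\begin{proof}
The critical points are the $A$-invariant oriented planes. A periodic orbit is a
one-dimensional orbit of $T^s$. Its period $T$ is determined by its isotropy
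group, and only finitely many isotropy groups occur. Finally $e^{i\sigma}$ is an
eigenvalue of $\exp(TA)$.
\end{proof}

\section{The cohomological equation and an arc of critical points}
\label{sec:stop}

In this section $T^s=\R^s/2\pi\Z^s$ with $s\ge2$, and $a$ is any vector
satisfying \eqref{eq:dio}. We write $\partial_a$ for the derivative on $T^s$ in
the direction $a$, and $|\theta|$ for the distance of $\theta\in T^s$ from $0$.

\begin{lem}
\label{lem:cohom}
Let $g$ be a smooth function on $\R^s$ with integral zero and with support in
the unit ball. For $0<d\le1$ regard $g(\theta/d)$ as a function on $T^s$. Then
the equation $\partial_au=g(\theta/d)$ has a smooth solution with
\[
|\partial^\alpha u|\le C_\alpha\,d^{\,3/4-|\alpha|},
\]
where $C_\alpha$ does not depend on $d$.
\end{lem}

\begin{proof}
By \eqref{eq:dio} the numbers $\langle m,a\rangle$ with $|m|\le N$ have mutual
distance at least $c(2N)^{1-s}$. They include $0$, and there are at most
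$(2N+1)^s$ of them. Hence
\[
\sum_{0<|m|\le N}|\langle m,a\rangle|^{-1}\le CN^{s-1}\log(2N)\le C'N^{s-3/4}.
\]
The Fourier coefficients of $g(\theta/d)$ are bounded by
$C_Md^s(1+d|m|)^{-M}$ for every $M$, and the constant coefficient vanishes. We
divide by $i\langle m,a\rangle$ and sum over the shells $N/2<|m|\le N$ with
$N=1,2,4,\dots$. For large $M$ this gives
\[
|\partial^\alpha u|\le C\,d^s\sum_N N^{|\alpha|+s-3/4}(1+dN)^{-M}
\le C_\alpha\, d^{\,3/4-|\alpha|}.\qedhere
\]
\end{proof}

Let $l\ge0$ and $X=T^s\times\R^l\times\R$. We use coordinates
$q=(\theta,y,t)$ and momenta $p=(p_\theta,p_y,p_t)$, and we put
$\mu(p)=\langle a,p_\theta\rangle$. Let $\kappa(t)>0$ be a smooth function such
that $\tau=\kappa'/\kappa$ and each of its derivatives are bounded. This weight
will account for the conical ends of the arc. We put $\bar p=p/\kappa(t)$ and
use $(\theta,y,t,\bar p)$ as coordinates on $T^*X$. Finally let
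\[
D=|\theta|+|y|+|\bar p|,\qquad \gamma^\circ=\{D=0\}\cong\R .
\]

\begin{pro}
\label{pro:stop}
Let $\mathcal O$ be a neighbourhood of the origin in the space of the variables
$(y,\bar p)$. There is a continuous function
$K=\kappa(t)\,k(\theta,y,t,\bar p)$ on $T^*X$ which is smooth outside
$\gamma^\circ$ and has the following properties.
\begin{itemize}
\item[(a)] There is a compact set $N\subset\mathcal O$ such that $K=\mu$ if
$(y,\bar p)\notin N$. Also $K=\mu$ if $|\theta|\ge1$.
\item[(b)] Outside $\gamma^\circ$, on every set on which $D$ is bounded,
\[
|\partial_t^{\,i}\partial^\alpha k|\le C\,D^{\,s+1/2-|\alpha|}
\qquad (i+|\alpha|\le s),
\]
where $\alpha$ refers to the variables $(\theta,y,\bar p)$.
\item[(c)] Outside $\gamma^\circ$ the Hamiltonian vector field of $K$ has no
zeros and no periodic orbits. If $\kappa\equiv1$, then $K$ does not depend on
$t$, and the induced vector field in the variables $(\theta,y,p)$ has no zeros
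and no periodic orbits outside the origin.
\end{itemize}
\end{pro}

\begin{proof}
\emph{Step 1: the generating function.}
Let $0<\delta<1/16$ and $\lambda=\delta^{1/2-s}$. We have
$\lambda\delta^s\to0$ as $\delta\to0$. So we can fix $\delta$ small enough that
there is a smooth function $g$ on $\R^s$, supported in the open unit ball, with
\[
\int g=0,\qquad -\frac1{4\lambda}\le g\le1,\qquad
g(\theta)=1\ \text{ for }|\theta|\le2\delta .
\]
Let $R=10\lambda$. Choose a smooth odd function $f$ with
$-1/(4\lambda)\le f'\le1$ such that $f(x)=x$ on $[0,1]$, $f=0$ on
$[R,\infty)$, and $0\le f(x)\le\min(x,2)$ for $x\ge0$. Choose also a smooth
function $0\le\chi\le1$ on $\R^l\times\R^{s+l}$ which equals $1$ on the unit
ball and is supported in the open ball of radius $2$.

We describe $\bar p$ by the linear coordinates $\bar\mu=\mu(\bar p)$ and
$\eta\in\R^{s+l}$, where $\eta$ consists of all components of $\bar p$ but the
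first. For a second momentum variable $P$, let $(E,\xi)$ be the corresponding
coordinates of $P/\kappa(t)$. With constants $0<e,\ell\le1$ to be fixed below,
we put for $j\ge1$
\[
d_j=\delta^j,\qquad e_j=e\,d_j^{\,s+1/2},\qquad \ell_j=\ell\,d_j^{\,1/2},
\]
so that $\lambda^je_j=e\,d_j$, and
\[
g_j=\lambda^jg(\theta/d_j),\qquad f_j=e_jf(E/e_j),\qquad
\chi_j=\chi\bigl((y,\xi)/\ell_j\bigr).
\]
The support of $f_j\chi_j$ lies in
\[
N_j=\{(y,E,\xi):\ |E|\le Re_j,\ |(y,\xi)|\le2\ell_j\}.
\]
These sets decrease to the origin. Since $Re_{j+1}<e_j$ and
$2\ell_{j+1}<\ell_j$, we have for $i<j$
\begin{equation}
\label{eq:nested}
f_i=E \text{ and } \chi_i=1 \text{ near } N_j,\qquad
g_i=\lambda^i \text{ near } \{|\theta|\le d_j\}.
\end{equation}
Lemma~\ref{lem:cohom} provides functions $u_j$ with $\partial_au_j=g_j$ and
$|\partial^\alpha u_j|\le C_\alpha\lambda^jd_j^{\,3/4-|\alpha|}$. We define
\[
S(\theta,y,E,\xi)=\sum_{j\ge1}u_j(\theta)\,f_j(E)\,\chi_j(y,\xi),
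\qquad \mathcal S(q,P)=\kappa(t)\,S .
\]
The sum is locally finite where $(y,E,\xi)\ne0$. The equation
$p=P+\partial_q\mathcal S(q,P)$ reads
\begin{align}
\label{eq:mu}
\bar\mu&=E+\sum_{j\ge1}g_jf_j\chi_j,\\
\label{eq:eta}
\eta&=\xi+B,\qquad
B=\bigl(\partial_{\theta_2}S,\dots,\partial_{\theta_s}S,\ \partial_yS,\
\tau\,(S-E\partial_ES-\xi\cdot\partial_\xi S)\bigr).
\end{align}
We shall solve these equations for $(E,\xi)$ and put $k=E$.

Let $B_j$ be the contribution of the $j$-th summand of $S$ to $B$. At the scale
$j$ we use the variables
\[
\theta'=\frac{\theta}{d_j},\qquad E'=\frac{E}{e_j},\qquad
\bar\mu'=\frac{\bar\mu}{e\,d_j},\qquad
(y',\xi',\eta')=\frac{(y,\xi,\eta)}{\ell_j}.
\]
Put $\eps_0=e/\ell^2$ and $B_j'=\ell_j^{-1}(B_1+\dots+B_j)$. We claim that for
$(y,E,\xi)\in N_j$ and all $\theta,t$,
\begin{equation}
\label{eq:B}
\bigl|\partial^\beta_{(\theta',y',t,E',\xi')}B_j'\bigr|\le C_\beta\,\eps_0 ,
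\end{equation}
with $C_\beta$ independent of $j$, $e$ and $\ell$.

Indeed, by \eqref{eq:nested} the summands of $S$ with $i<j$ are equal to
$u_i(\theta)E$ there. So they contribute only to the first $s-1$ components of
$B$. These components of $B_j'$ are bounded by
\[
C\,\frac{e_j}{\ell_j}\sum_{i\le j}\lambda^id_i^{-1/4}
\le 2C\,\frac e\ell\,d_j^{\,1/4}.
\]
The other components are bounded by
$C\lambda^jd_j^{\,3/4}e_j\ell_j^{-2}=C\eps_0d_j^{\,3/4}$. Differentiation with
respect to $t$ and the primed variables changes only the constants. This proves
\eqref{eq:B}.

The same estimates give $|B_j|\le C\eps_0\ell_j$, and we also have
$|g_jf_j|\le2ed_j$. Hence the series in \eqref{eq:mu} and \eqref{eq:eta}
converge uniformly. Their sums are continuous and vanish for $E=0$. We now fix
first $\ell$ and then $e$ so small that $N_1\subset\mathcal O$ and that
$\eps_0$ is as small as Steps 2 and 3 require.

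\smallskip
\emph{Step 2: solving the equations.}
Near a point with $(y,E,\xi)\in N_j\setminus N_{j+1}$ we have $B=\ell_jB_j'$.
So \eqref{eq:B} gives $|\partial_\xi B|\le1/2$ for small $\eps_0$. Therefore
\eqref{eq:eta} determines $\xi$ as a continuous function of $(q,E,\eta)$, which
is smooth where $(y,E,\xi)\ne0$. We insert this function into \eqref{eq:mu} and
show that $\bar\mu$ is then strictly increasing in $E$.

Let $Z_j$ be the closed set where $|\theta|\le d_j$ and $(y,E,\xi)\in N_j$.
Outside $Z_1$ equation \eqref{eq:mu} reads $\bar\mu=E$. Near a point of
$Z_j\setminus Z_{j+1}$ the terms with index greater than $j$ vanish, and by
\eqref{eq:nested} the equation becomes
\begin{equation}
\label{eq:scaled}
\bar\mu'=c_jE'+g(\theta')f(E')\chi(y',\xi'),\qquad
c_j=\lambda^{-j}\sum_{i=0}^{j-1}\lambda^i\in
\Bigl[\frac1\lambda,\frac2\lambda\Bigr].
\end{equation}
There are two cases.
\begin{itemize}
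\item[(i)] If $(y,E,\xi)\in N_{j+1}$, then $\chi(y',\xi')=1$ near the point, and
$\xi'$ does not occur in \eqref{eq:scaled}.
\item[(ii)] Otherwise \eqref{eq:eta} reads $\eta'=\xi'+B_j'$ near the point. By
\eqref{eq:B}, all derivatives of $\xi'$ with respect to
$(\theta',y',t,E',\eta')$ are bounded independently of $j$, and
$|\partial\xi'/\partial E'|\le C\eps_0$.
\end{itemize}
Since $gf'\ge-1/(4\lambda)$, in both cases we obtain at fixed $(q,\eta)$
\begin{equation}
\label{eq:mono}
\frac{\partial\bar\mu'}{\partial E'}\ge\frac3{4\lambda}-C\eps_0\ge\frac1{2\lambda}.
\end{equation}
Thus $\partial\bar\mu/\partial E\ge1/2$ wherever $(y,E,\xi)\neq0$.

It follows that for every $q$ the map $(E,\xi)\mapsto(\bar\mu,\eta)$ is
bijective. It fixes the points with $E=0$ and those with
$(y,E,\xi)\notin N_1$. Its inverse depends continuously on $(q,\bar p)$, and
smoothly outside
\[
Y=\{y=0,\ p=0\}.
\]
We define $k=E$, that is $K=\mu(P)$. Then (a) holds with $N=N_1$.

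Near a point of $Y\setminus\gamma^\circ$ only finitely many $g_j$ are non-zero,
and for these $j$ we have $f_j\chi_j=E$. Hence there
\begin{equation}
\label{eq:onY}
K=\frac{\mu}{1+\sum_jg_j(\theta)},
\end{equation}
and the denominator is positive. So $K$ is smooth outside $\gamma^\circ$.

\smallskip
\emph{Step 3: proof of (b).}
From now on constants may depend on $e$ and $\ell$. Outside $Z_1$ we have
$k=\bar\mu$, and $D$ is bounded away from zero. So consider a point of
$Z_j\setminus Z_{j+1}$. We differentiate \eqref{eq:scaled} implicitly and use
(i), (ii) and \eqref{eq:mono}. This shows that $E'$ and all its derivatives with
respect to $(\theta',y',t,\bar\mu',\eta')$ are bounded independently of $j$.
Since $\ell_j\ge\ell d_j$, we get
\[
|\partial_t^{\,i}\partial^\alpha k|\le C\,e_j\,d_j^{-|\alpha|}
\le C\,d_j^{\,s+1/2-|\alpha|}.
\]
The exponent is positive for $|\alpha|\le s$. So it suffices to show that
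$D\ge c\,d_j$ with $c>0$ independent of $j$. The point is not in $Z_{j+1}$,
hence one of the following holds.
\begin{itemize}
\item $|\theta|>d_{j+1}=\delta d_j$.
\item $|E|>Re_{j+1}$. Then $|E'|>10\delta$, and \eqref{eq:scaled} gives
$|\bar\mu'|\ge3|E'|/(4\lambda)$.
\item $|(y,\xi)|>2\ell_{j+1}$. Then we are in case (ii), and for small $\eps_0$
we have $|\eta-\xi|\le C\eps_0\ell_j\le\ell_{j+1}$. Hence
$|(y,\eta)|\ge\ell_{j+1}$.
\end{itemize}
In each case $D\ge c\,d_j$.

\smallskip
\emph{Step 4: proof of (c).}
By \eqref{eq:onY} the Hamiltonian vector field on $Y\setminus\gamma^\circ$ is a
positive multiple of $\partial_a$. So this set is invariant. It contains no
periodic orbit, because by \eqref{eq:dio} and $s\ge2$ no non-zero multiple of
$a$ lies in $2\pi\Z^s$.

Outside $Y$ the map $(q,p)\mapsto(q+\partial_P\mathcal S,P)$ is a local
symplectomorphism which transforms $K$ into $\mu(P)$. Hence along every orbit
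outside $Y$
\[
\frac{d}{d\,{\rm time}}\bigl(\theta+\partial_{P_\theta}\mathcal S(q,P)\bigr)=a .
\]
This excludes zeros. For an orbit of period $T$ it gives $Ta\in2\pi\Z^s$, which
is impossible. If $\kappa\equiv1$, then $\mathcal S$, $P$ and $K$ do not depend
on $t$. In that case the argument uses only the periodicity of $(\theta,y,p)$.
\end{proof}

\section{Collapsing the arc}
\label{sec:collapse}

Let $V=\R^2\times\comp^{d}$ with $d\ge1$, and write its points as $x=(v,w,z)$.
We use the symplectic form $dw\wedge dv+\Omega_z$, where
$\Omega_z=\sum_j d\,{\rm Re}\,z_j\wedge d\,{\rm Im}\,z_j$. Let
\[
\gamma=[-1,1]\times\{0\}\times\{0\},\qquad P_\pm=(\pm1,0,0),\qquad \nu=1-|v| .
\]
We call a function $K$ \emph{admissible} if it is smooth on $U\setminus\gamma$
for a neighbourhood $U$ of $\gamma$ and satisfies there
\begin{align}
\label{eq:K1}
|\partial^\beta K|&\le C\,{\rm dist}(x,\{P_\pm\})^{2-|\beta|}
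&&\text{for } |\beta|\le2,\\
\label{eq:K2}
|\partial_v^{\,i}\partial_{w,z}^\alpha K|&\le
C\,|(w,z)|^{5/2-|\alpha|}\,\nu^{-1/2-i}
&&\text{for } i+|\alpha|\le2,\ |(w,z)|\le\nu .
\end{align}

\begin{pro}
\label{pro:collapse}
For every $\rho_0>0$ there is a smooth symplectomorphism
$\Psi:V\setminus\{0\}\to V\setminus\gamma$ with the following properties.
\begin{itemize}
\item[(a)] $\Psi$ is the identity outside $\{|v|\le4,\ |(w,z)|\le\rho_0\}$.
\item[(b)] If $K$ is admissible, then $K\circ\Psi$ extends to a function of
class $C^{1,1}$ near the origin, and the origin is a critical point.
\end{itemize}
\end{pro}

\begin{proof}
\emph{Step 1: a family of maps of the line.}
There are a constant $c>0$ and a smooth convex function $\Gamma$ on $\R$ with
\[
\Gamma(u)=c|u|^{-1/4}\ \ (u\le-1),\qquad \Gamma(u)=u\ \ (u\ge1),\qquad
\Gamma'-u\Gamma''>0 .
\]
To see this, let $\Gamma'$ increase on $[0,1]$ from $1/2$ to $1$ with
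$d\log\Gamma'/d\log u<1$. Then $0<\Gamma(0)<1/2$, and for small $c$ there is a
convex extension to $u<0$ of the required form. Note that $0<\Gamma'\le1$.

Choose an odd smooth function $b$ on $(-1,1)$ with $b'>0$ and
$b(v)=c(1-v)^{-1/4}$ for $v\ge1/2$. Choose a smooth function $h_\infty$ on
$[3/2,\infty)$ with $1\le h_\infty'\le2$ which equals $v-1$ near $3/2$ and
equals $v$ for $v\ge4$. We may assume that $\rho_0<1/4$ and that
$\rho_0^{5/4}b'\le1$ on $[0,1/2]$. For $0<\rho\le\rho_0$ let $h_0(v,\rho)$ be
odd in $v$ and given by
\[
h_0(v,\rho)=\begin{cases}
\rho^{5/4}\,b(v), & 0\le v\le1-\rho,\\
\rho\,\Gamma\bigl((v-1)/\rho\bigr), & 1/2\le v\le3/2,\\
h_\infty(v), & v\ge3/2 .
\end{cases}
\]
The formulas agree on the overlaps.

Choose a smooth function $\psi(\rho)$ with $0\le\rho\psi'<1$ which vanishes for
$\rho\le\rho_1$, for some $\rho_1>0$, and equals $1$ for $\rho\ge\rho_0/2$. Put
$h=(1-\psi)h_0+\psi v$. Then for all $\rho>0$
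\begin{equation}
\label{eq:h}
\partial_vh>0,\qquad \partial_\rho(\rho\,\partial_vh)>0 .
\end{equation}
Indeed, both inequalities hold for $h_0$, and
\[
\partial_\rho(\rho\,\partial_vh)=(1-\psi)\,\partial_\rho(\rho\,\partial_vh_0)
+\psi+\rho\psi'\,(1-\partial_vh_0).
\]
For $|v|\le3/2$ the last term is non-negative. For $|v|\ge3/2$ the sum is at
least $1-\rho\psi'$.

\smallskip
\emph{Step 2: the map $\Psi$.}
On a further copy of $V\setminus\gamma$, with coordinates $(v,\tilde w,z)$, let
\[
J=\tfrac12|z|^2,\qquad \rho=(\tilde w^2+2J)^{1/2},\qquad
W(v,\tilde w,J)=\tilde w\,h(v,\rho).
\]
Near a point with $\rho=0$ and $|v|>1$ the function $h$ does not depend on
$\rho$. Hence $W$ is smooth on $V\setminus\gamma$. By \eqref{eq:h},
\[
W_{v\tilde w}=\Bigl(1-\frac{\tilde w^2}{\rho^2}\Bigr)\partial_vh+
\frac{\tilde w^2}{\rho^2}\,\partial_\rho(\rho\,\partial_vh)>0 ,
\]
and $W_{v\tilde w}\ge1$ where $\rho=0$. We define
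\[
\Phi_1(v,\tilde w,z)=(v,\,W_v,\,z),\qquad
\Phi_2(v,\tilde w,z)=(W_{\tilde w},\,\tilde w,\,e^{iW_J}z).
\]
Both maps are the identity where $|v|>4$ or $\rho>\rho_0$.

For fixed $(v,z)$ the map $\tilde w\mapsto W_v$ is a diffeomorphism of $\R$,
unless $z=0$ and $|v|\le1$. In that case it is a diffeomorphism of
$\R\setminus\{0\}$. So $\Phi_1$ is a diffeomorphism of $V\setminus\gamma$.

For fixed $(\tilde w,J)\neq0$ the map $v\mapsto W_{\tilde w}$ is a
diffeomorphism of $\R$. For $(\tilde w,J)=0$ it maps $\{|v|>1\}$ bijectively
onto $\R\setminus\{0\}$. So $\Phi_2$ is a bijection onto $V\setminus\{0\}$.

The identity $d(dW)=0$ gives
\[
dW_v\wedge dv+\Omega_z=d\tilde w\wedge dW_{\tilde w}+\Omega_z+dJ\wedge dW_J .
\]
The two sides are the pull-backs of the symplectic form by $\Phi_1$ and by
$\Phi_2$. Hence $\Phi_2$ is a diffeomorphism as well, and
$\Psi=\Phi_1\circ\Phi_2^{-1}$ is a symplectomorphism satisfying (a).

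\smallskip
\emph{Step 3: proof of (b).}
Write $\tilde x=(\tilde v,\tilde w,\tilde z)=\Phi_2(v,\tilde w,z)$ and
$x=\Psi(\tilde x)$. It suffices to prove that for small $\tilde x\ne0$
\begin{equation}
\label{eq:goal}
|\partial^\beta(K\circ\Psi)(\tilde x)|\le C\,|\tilde x|^{2-|\beta|}
\qquad(|\beta|\le2).
\end{equation}
We have $\rho\le|\tilde x|$, so we may assume $\rho<\rho_1$. If
$|v|\ge1+\rho$, then $|\tilde v|\ge|v|-1$. So we may also assume that $|v|<3/2$
and that $x$ is close to $\gamma$. We treat $v\ge0$; the other case is
symmetric.

Suppose first that $v\ge1-2\rho$. This is a closed cone with vertex $P_+$ which
meets $\gamma$ only in the vertex. On it
$W=\tilde w\rho\,\Gamma((v-1)/\rho)$ is homogeneous of degree two in
$(v-1,\tilde w,z)$. Thus $\Phi_1-P_+$ and $\Phi_2$ are homogeneous of degree
one. Away from the vertex they are local diffeomorphisms without zeros, and the
cross-section of the cone is compact. It follows that $|x-P_+|$ is comparable
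to $|\tilde x|$, that $|D\Psi|\le C$, and that $|D^2\Psi|\le C/|\tilde x|$. Now
\eqref{eq:goal} follows from \eqref{eq:K1}.

Suppose next that $0\le v\le1-2\rho$, that is $\nu\ge2\rho$. Here
$W=\varphi\,b(v)$ with $\varphi=\tilde w\rho^{5/4}$, and $\Psi$ is given by
\begin{equation}
\label{eq:psi}
b(v)=\frac{\tilde v}{\varphi_{\tilde w}},\qquad w=\varphi\,b'(v),\qquad
z=e^{-i\varphi_Jb(v)}\,\tilde z .
\end{equation}
The functions $\varphi$, $\varphi_{\tilde w}$, $\varphi_J$ are homogeneous in
$(\tilde w,\tilde z)$ of degrees $9/4$, $5/4$, $1/4$, and
$\varphi_{\tilde w}\ge\rho^{5/4}$. Moreover $|b^{(i)}|\le C_i\nu^{-1/4-i}$ and
$1/b'\le C\nu^{5/4}$. We put
\[
r=\rho^{5/4}\nu^{-1/4}\le\rho .
\]
Let $\partial^i$ be a derivative of order $i=1,2$ with respect to $\tilde x$.
The first equation in \eqref{eq:psi} gives
$|\partial^i(b(v))|\le C\nu^{-1/4}r^{-i}$. The first two derivatives of the
inverse function of $b$ are $O(\nu^{5/4})$ and $O(\nu^{3/2})$. Together with
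the other two equations in \eqref{eq:psi} and $r\le\rho\le\nu$, this yields
\[
|\partial^iv|\le C\,\nu\,r^{-i},\qquad
|\partial^iw|+|\partial^iz|\le C\,\rho\,r^{-i}.
\]
Since $|w|=|\tilde w|\,\partial_vh\le|\tilde w|$, we have
$|(w,z)|\le\rho\le\nu$. Hence \eqref{eq:K2} and the chain rule give, for
$|\beta|\le2$,
\begin{equation}
\label{eq:inner}
|\partial^\beta(K\circ\Psi)|\le C\,\rho^{5/2}\nu^{-1/2}\,r^{-|\beta|}
=C\,r^{2-|\beta|}.
\end{equation}
As $r\le\rho\le|\tilde x|$, this proves \eqref{eq:goal}.
\end{proof}

\section{Proof of the Theorems}
\label{sec:proof}

We use two standard normal forms for a Hamiltonian action of a torus, cf.\
\cite{GS}.
\begin{itemize}
\item A neighbourhood of a compact invariant Lagrangian submanifold $L$ is
equivariantly symplectomorphic to a neighbourhood of the zero section in
$T^*L$.
\item A neighbourhood of a free orbit of a torus $T$ is equivariantly
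symplectomorphic to a neighbourhood of $T\times\{0\}$ in
$T^*T\times\R^{2d}$, where the action on $\R^{2d}$ is trivial.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=2s+1$ with $s\ge2$, and write $\R^{n+1}=\comp^s\oplus\R^2$. By
Lemma~\ref{lem:katok} the function $\mu$ has $n+1$ critical points. We shall
merge the two points $P_\pm$ given by the plane $\R^2$.

\smallskip
\emph{The arc.}
Fix a unit vector $x_*\in\R^2$. The oriented great circles through $x_*$ form a
$T^s$-invariant Lagrangian sphere $L\subset Q$ on which $\mu$ vanishes. We
identify $L$ with the unit sphere in $x_*^\perp=\comp^s\oplus\R$, so that
$P_\pm=(0,\pm1)$. We also identify a neighbourhood of $L$ equivariantly with a
neighbourhood $U$ of the zero section in $T^*L$.

Let $y\mapsto(r_1(y),\dots,r_s(y))$ be a diffeomorphism from $\R^{s-1}$ onto the
part of $S^{s-1}$ where all coordinates are positive. Then
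\[
(\theta,y,t)\longmapsto\Bigl(\frac{\zeta}{\cosh t},\ \tanh t\Bigr),\qquad
\zeta_j=r_j(y)e^{i\theta_j},
\]
identifies $X=T^s\times\R^{s-1}\times\R$ with an open subset of $L$. On
$U\cap T^*X$ we have $\mu=\langle a,p_\theta\rangle$. The set
$\gamma=\gamma^\circ\cup\{P_\pm\}$ is half of a great circle of $L$.

We apply Proposition~\ref{pro:stop} with $\kappa=1/\cosh^2t$ and put
$\mathcal N=\{(y,\bar p)\in N\}$. A covector in $\mathcal N$ has length at most
$C|\bar p|/\cosh t$ in the round metric of $L$. So for small $\mathcal O$ the set
$\mathcal N\cup\{P_\pm\}$ is a compact subset of $U$. Let $K_1=K$ on
$\mathcal N$ and $K_1=\mu$ on the rest of $Q$. Then $K_1$ is smooth on
$Q\setminus\gamma$.

The set $\mathcal N$ is $T^s$-invariant. Hence an orbit of $K_1$ in
$Q\setminus\gamma$ either is an orbit of $\mu$ outside $\mathcal N$, or it stays
in $\mathcal N$. By Proposition~\ref{pro:stop}(c) we conclude:
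\begin{itemize}
\item[$(*)$] On $Q\setminus\gamma$ the function $K_1$ has exactly $2s=n-1$
critical points. Each of its periodic orbits is a periodic orbit of $\mu$ near
which $K_1=\mu$.
\end{itemize}

\emph{Admissibility.}
Project $L$ stereographically from the point opposite to the midpoint of
$\gamma$, and lift this chart to the cotangent bundle. We obtain symplectic
coordinates $x=(v,w,z)$ in which $\gamma$ and $P_\pm$ are as in
Section~\ref{sec:collapse}. We claim that $K_1$ is admissible.

Since $s\ge2$, Proposition~\ref{pro:stop}(b) implies, for bounded $D$,
\begin{equation}
\label{eq:conormal}
|\partial_t^{\,i}\partial^\alpha k|\le C\,D^{\,5/2-|\alpha|}
\qquad(i+|\alpha|\le2).
\end{equation}
An estimate of this form is preserved under multiplication by a smooth
function. It is also preserved under a change of coordinates which maps the axis
$\{D=0\}$ to the new axis, because the derivatives of a transversal coordinate
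in the direction of the axis are $O(D)$. The new constant depends only on
$C^3$-bounds for the factor, the coordinate change and its inverse. This gives
\eqref{eq:K1} and \eqref{eq:K2} away from $P_\pm$.

Near $P_+$ we use the smooth chart $q_0=e^{-t}\zeta$ of $L$ and its dual momenta
$p_0$. In this chart $\kappa=4|q_0|^2(1+|q_0|^2)^{-2}$. The set $\mathcal N$
lies in a closed cone on which $|p_0|\le C|q_0|$ and $y$ is bounded. The
dilation of $(q_0,p_0)$ by a factor $r$ fixes $\theta$ and $y$, replaces $t$ by
$t-\log r$, and multiplies $p$ by $r^2$.

Now magnify the shell $r/2\le|x-P_+|\le2r$ by the factor $1/r$. On its
intersection with a slightly larger cone, the functions
$(\theta,y,t+\log r,\bar p)$ are coordinates. This coordinate change, its
inverse and the function $r^{-2}\kappa$ are bounded in $C^3$ uniformly for small
$r$. Outside $\mathcal N$ we have $K_1=\mu$, and $\mu$ vanishes at $P_+$
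together with its differential. Hence on the magnified shell $r^{-2}K_1$ is
bounded in $C^2$ and satisfies \eqref{eq:conormal} along $\gamma$, with
constants independent of $r$. Undoing the magnification gives \eqref{eq:K1}
and, with $r=\nu$, \eqref{eq:K2}. The argument at $P_-$ is the same.

\smallskip
\emph{The metric.}
Choose $\rho_0$ so small that the set $\{|v|\le4,\ |(w,z)|\le\rho_0\}$ lies in
$U$. Let $P_0\in Q$ be the origin of the chart. By
Proposition~\ref{pro:collapse}(a), $\Psi$ extends by the identity to a
symplectomorphism $Q\setminus\{P_0\}\to Q\setminus\gamma$. By
Proposition~\ref{pro:collapse}(b), $K_1\circ\Psi$ extends to a function
$K_2\in C^{1,1}(Q)$ for which $P_0$ is a critical point. This function is smooth
outside $P_0$, and by $(*)$ it has exactly $n$ critical points.

The Hamiltonian vector field of $K_2$ is Lipschitz. So a non-constant periodic
orbit of $K_2$ avoids $P_0$. By $(*)$ its image under $\Psi$ is a periodic orbit
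of $\mu$ with the same period and the same value of the Hamiltonian. Since
$\dim Q\ge8$, this image bounds a disc in $Q\setminus\gamma$, and $\Psi^{-1}$
preserves the symplectic area of the disc. By \eqref{eq:phase} the two orbits
have the same type. Lemma~\ref{lem:katok} now shows that the periodic orbits of
$K_2$ have only finitely many types.

By Lemma~\ref{lem:lift} there are arbitrarily small $\eps>0$ for which
$F_{\eps K_2}$ has exactly $n$ geometrically distinct closed geodesics. The
metric is smooth except at the velocity vectors of the great circle $P_0$. It is
not reversible, because the number of its closed geodesics is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Now $s=[(n+1)/2]$, and $\mu$ has $2s$ critical points. The action of $T^s$ on
$Q$ has a finite kernel. The quotient by this kernel is again a torus of
dimension $s$, and it has free orbits. The frequency vector still satisfies
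\eqref{eq:dio} with respect to its lattice, and we continue to call it $a$.
Near a free orbit we have coordinates
\[
(\theta,I,x)\in T^*T^s\times\R^{2d},\qquad \mu=\mu_0+\langle a,I\rangle,
\]
where $I$ and $x$ range over small balls and $d=n-1-s\ge2$.

Choose a smooth function $G$ on the $x$-ball with the following properties. The
set $G^{-1}([-1,1])$ is compact and $0$ is a regular value. The Hamiltonian flow
on $\Sigma=G^{-1}(0)$ has positive topological entropy and only countably many
periodic orbits. To find $G$, deform a round sphere inside a flow box so that an
iterate of a return map has a horseshoe. The horseshoe persists under small
perturbations. After a generic perturbation all periodic orbits on the given
level are non-degenerate \cite{Ro}, and so they are countable in number.

Let $k(\theta,p_\theta,p_t)$ be the function of Proposition~\ref{pro:stop} for
$l=0$ and $\kappa\equiv1$. By part (b) it is of class $C^s$, and its
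differential vanishes at the origin. Put $a^*=a/|a|^2$ and
\[
K(\theta,I,x)=\mu_0+k\bigl(\theta,\ I-G(x)a^*,\ G(x)\bigr)+G(x).
\]
This function equals $\mu$ outside the set
$\mathcal N=\{(I-Ga^*,G)\in N\}$. That set is $T^s$-invariant, and it is compact
if $\mathcal O$ is small. So $K$ extends by $\mu$ to a function in $C^s(Q)$, and
its flow leaves $\mathcal N$ invariant.

In $\mathcal N$ the function $G$ is a first integral. The pair
$(\theta,I-Ga^*)$ moves according to the Hamiltonian $k(\cdot,\cdot,G)$. By
Proposition~\ref{pro:stop}(c), all critical points and periodic orbits in
$\mathcal N$ therefore lie in $\{\theta=0,\ I=0\}\times\Sigma$. This set is
invariant, and on it the flow of $K$ is the flow of $G$.

It follows that $K$ has the same $2s$ critical points as $\mu$, that its
periodic orbits have countably many types, and that its flow has positive
topological entropy. By Lemma~\ref{lem:lift}, for all small $\eps>0$ outside a
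countable set, $F_{\eps K}$ has exactly $2s$ geometrically distinct closed
geodesics. Its geodesic flow has positive topological entropy because its factor
$\phi_K^{\eps t}$ does.

Finally let $z$ be a critical point. Near $z$ we have $K=\mu$. So the
eigenvalues of the linearized Poincar\'e mapping have the form
$\exp\bigl(2\pi i\,\eps\omega/(1+\eps\mu(z))\bigr)$, where the $\omega\ne0$ are
the frequencies of the flow of $\mu$ at $z$. After discarding countably many
further values of $\eps$, none of them is a root of unity. Then the metric is
bumpy.
\end{proof}

\begin{rem}
\rm
The metrics $F_{\eps K}$ are invariant under the antipodal map. Hence both
theorems hold also for the real projective space $\R P^n$. Among these metrics
the number $n$ in Theorem~\ref{thm:main} is the least possible: since
$[\Omega]^{n-1}\ne0$, every function $K$ on $Q$ has at least $n$ critical
points.
\end{rem}

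\begin{rem}
\rm
The function $K_2$ is not of class $C^2$ at $P_0$. In a cone around the positive
$\tilde v$-axis it is a translate of $\mu$, whose Hessian at $P_+$ is
non-degenerate. On the hyperplane $\tilde v=0$, however, its gradient is
$O(|\tilde x|^{5/4})$ by \eqref{eq:inner}. We do not know whether a metric of
class $C^2$ on an odd-dimensional sphere can have only $n$ closed geodesics. By
Theorem~\ref{thm:main}, a proof of Anosov's bound for smooth metrics has to use
more than bounded second derivatives along the closed geodesics, even near the
round metric. The case $n=3$ is also left open, because
Proposition~\ref{pro:stop} needs two independent frequencies.
\end{rem}

\small
\begin{thebibliography}{DLW}
\bibitem[An]{An} D.V. Anosov, Geodesics in Finsler geometry, Proc. ICM
(Vancouver 1974), vol.~2, 293--297.
\bibitem[AK]{AK} D.V. Anosov, A.B. Katok, New examples in smooth ergodic
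theory. Ergodic diffeomorphisms, Trans. Moscow Math. Soc. 23 (1970), 1--35.
\bibitem[Ba]{Ba} V. Bangert, On the existence of closed geodesics on
two-spheres, Internat. J. Math. 4 (1993), 1--10.
\bibitem[BL]{BL} V. Bangert, Y. Long, The existence of two closed geodesics on
every Finsler 2-sphere, Math. Ann. 346 (2010), 335--366.
\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere, S. Seyfaddini, A $C^0$
counterexample to the Arnold conjecture, Invent. Math. 213 (2018), 759--809.
\bibitem[CDZ]{CDZ} Z. Chen, S. Deng, H. Zhang, Infinitely many closed geodesics
on manifolds with finite fundamental group, arXiv:2612.19995.
\bibitem[Ci]{Ci} E. \c{C}ineli, A generalized pseudo-rotation with positive
topological entropy, preprint (2023).
\bibitem[CGG]{CGG} E. \c{C}ineli, V.L. Ginzburg, B.Z. G\"urel, Closed orbits of
dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures,
arXiv:2410.13093.
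\bibitem[DD]{DD} G. Dong, H. Duan, Multiplicity and non-hyperbolicity of closed
geodesics on pinched Finsler spheres, arXiv:2611.39404.
\bibitem[DL]{DL} H. Duan, Y. Long, Multiple closed geodesics on bumpy Finsler
$n$-spheres, J. Differential Equations 233 (2007), 221--240.
\bibitem[DLW]{DLW} H. Duan, Y. Long, W. Wang, The enhanced common index jump
theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler
manifolds, Calc. Var. Partial Differential Equations 55 (2016), Art.~145.
\bibitem[Fr]{Fr} J. Franks, Geodesics on $S^2$ and periodic points of annulus
homeomorphisms, Invent. Math. 108 (1992), 403--418.
\bibitem[GS]{GS} V. Guillemin, S. Sternberg, Symplectic techniques in physics,
Cambridge Univ. Press, 1984.
\bibitem[Ka1]{Ka1} A.B. Katok, Ergodic perturbations of degenerate integrable
Hamiltonian systems, Math. USSR Izv. 7 (1973), 535--571.
\bibitem[Ka2]{Ka2} A.B. Katok, Lyapunov exponents, entropy and periodic orbits
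for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.
\bibitem[Lo]{Lo} Y. Long, Multiplicity and stability of closed geodesics on
Finsler 2-spheres, J. Eur. Math. Soc. 8 (2006), 341--353.
\bibitem[OA]{OA} OpenAI, Infinitely many closed geodesic images on every
Riemannian sphere, preprint (2026), github.com/openai/math.
\bibitem[Ox]{Ox} J.C. Oxtoby, Stepanoff flows on the torus, Proc. Amer. Math.
Soc. 4 (1953), 982--987.
\bibitem[Ra]{Ra} H.-B. Rademacher, The second closed geodesic on Finsler
spheres of dimension $n>2$, arXiv:math/0608160.
\bibitem[Ro]{Ro} R.C. Robinson, Generic properties of conservative systems,
Amer. J. Math. 92 (1970), 562--603.
\bibitem[SZ]{SZ} E. Shelukhin, J. Zhang, Hyperbolic to infinitely many
geodesics on spheres, arXiv:2612.21428.
\bibitem[Sh]{Sh} Shibata, A strictly convex $C^2$ energy hypersurface in $\R^4$
without elliptic Reeb orbits, arXiv:2612.21436.
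\bibitem[Wa]{Wa} W. Wang, On a conjecture of Anosov, Adv. Math. 230 (2012),
1597--1617.
\bibitem[Zi]{Zi} W. Ziller, Geometry of the Katok examples, Ergodic Theory
Dynam. Systems 3 (1983), 135--157.
\end{thebibliography}
\end{document}
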